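\documentclass[a4paper,12pt,reqno,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,lmodern,amsmath,amssymb,amsthm,enumerate}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\gA}{\mathbf{A}}
\newcommand{\gG}{\mathbf{G}}
\newcommand{\gH}{\mathbf{H}}
\newcommand{\gM}{\mathbf{M}}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
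\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{claim}{Claim}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}{Corollary}[introtheorem]
\numberwithin{equation}{section}

\title[Exceptional loci of Shimura varieties]{Finiteness theorems for the exceptional loci of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Shimura varieties which map finitely to a fixed one, for example all moduli spaces of abelian varieties of given dimension with arbitrary polarisation, endomorphisms and level structure. We prove that, once the simple factors have large volume, all entire curves outside the boundary and all subvarieties not of general type lie over finitely many special subvarieties, taken from one list for the whole family. This gives the conjectures of Green--Griffiths and Lang for these varieties in a form which locates the exceptional set. The main tool is a uniform theorem of Lefschetz type for integral local systems.
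\end{abstract}

\maketitle

\section{Introduction}

Nadel \cite{Nad} proved that a compactified Shimura variety with sufficiently deep full level structure has no entire curves outside its boundary. Brunebarbe \cite{Bru} proved that its subvarieties are of general type, again outside the boundary. Both results depend on the level cover being highly ramified along every boundary component, and both fail for other level structures. For instance, if $g\geq 2$, the moduli space of principally polarised abelian varieties with a point of order $N$ contains rational curves for every $N$: put the point on a fixed $B$ and vary the elliptic curve $E$ in $E\times B$.

The conjectures of Green--Griffiths \cite{GG} and Lang \cite{Lan} predict that on a variety of general type such exceptions are confined to a proper closed subset. We show that on large Shimura varieties they are confined to special subvarieties, and that finitely many of these suffice for an infinite family of Shimura varieties at once.

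Fix a connected Shimura variety $S=\Gamma\bs X$. A \textbf{Shimura variety over $S$} is a quotient $S'=\Gamma'\bs X'$, where $X'\subset X$ is a special subdomain and $\Gamma'\subset\Gamma$ is a congruence group acting on it. Torsion is allowed, and $S'$ is the coarse quotient. The \textbf{size} of $S'$ is its volume if its adjoint group is $\Q$-simple, and in general the least volume of a $\Q$-simple factor. Precise definitions are in Section~\ref{ssec:over}. We write $S'^*$ for the Baily--Borel compactification and $\partial S'$ for its boundary. The following is our main result (Theorem~\ref{main}).

\begin{introtheorem}\label{ThmA}
For every connected Shimura variety $S$ there exist a finite set $\cZ$ of special subvarieties of $S$ and a constant $v_0$ with the following property. Let $S'$ be a Shimura variety over $S$ of size greater than $v_0$. Let $\Sigma\subset S'$ be the union of the preimages of those members of $\cZ$ which do not contain the image of $S'$. Then:
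\begin{enumerate}[\rm (i)]
\item every irreducible subvariety of $S'$ of positive dimension not contained in $\Sigma$ is of general type and pseudo-Kobayashi hyperbolic;
\item the image of every non-constant holomorphic map $\C\to S'^*$ lies in $\Sigma\cup\partial S'$;
\item every holomorphic map from the punctured disc to $S'^*$ whose image is not contained in $\Sigma\cup\partial S'$ extends over the puncture.
\end{enumerate}
\end{introtheorem}

The set $\Sigma$ is a finite union of proper special subvarieties of $S'$. Both properties in (i) refer to a smooth projective model. The second means that the Kobayashi pseudodistance separates the points of a dense Zariski open subset.

Taking for $S$ the moduli space $\cA_g$ of principally polarised abelian varieties, we can treat all level structures simultaneously.

\begin{introcorollary}\label{CorA1}
There is a finite union $Z$ of proper special subvarieties of $\cA_g$ such that, for all but finitely many congruence subgroups of $\Sp_{2g}(\Z)$, the corresponding cover of $\cA_g$ satisfies {\rm (i)--(iii)} with $\Sigma$ the preimage of $Z$.
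\end{introcorollary}

Zarhin's trick, in the form given by Orr and Skorobogatov \cite[Section~4.1]{OS}, allows the polarisation to vary as well.

\begin{introcorollary}\label{CorA2}
For each $g$ there is a constant $v(g)$ with the following property. Let $S'$ be a connected moduli space of abelian varieties of dimension $g$ with a polarisation of any type, prescribed Hodge classes (such as endomorphisms) and any level structure. If $S'$ has size greater than $v(g)$, then {\rm (i)--(iii)} hold with $\Sigma$ a finite union of proper special subvarieties.
\end{introcorollary}

Shimura varieties with $\Q$-simple adjoint group, bounded dimension and bounded volume form finitely many isomorphism classes \cite{Bor,BP}. So in the $\Q$-simple case the condition on the size excludes only finitely many varieties.

The closest earlier results concern Hilbert modular varieties. Rousseau and Touzet \cite{RT} and Cadorel, Rousseau and Taji \cite{CRT} studied the conjectures of Green--Griffiths and Lang for large discriminant, and Bakker and Tsimerman \cite{BT18} treated torsion level covers. Cadorel \cite{Cad} and Cadorel, Diverio and Guenancia \cite{CDG} gave criteria for the existence of a proper exceptional subset in a quotient of a bounded symmetric domain. For the Kodaira dimension of orthogonal and unitary Shimura varieties themselves, see \cite{Ma,HMY}. For curves of bounded genus or gonality there are the geometric Frey--Mazur theorem for elliptic curves \cite{BT16} and the geometric torsion theorem of Looper and Yap \cite{LY}. A proof of the Green--Griffiths--Lang conjecture for surfaces has recently been announced \cite{Ent}, but in higher dimension the conjecture is open. It would not in any case say where the exceptional set lies.

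Theorem~\ref{ThmA} rests on a statement which involves no Hodge theory. Let $Y$ be a smooth projective variety, let $D$ be a simple normal crossings divisor and let $\V$ be a local system of free $\Z$-modules of finite rank on $Y\setminus D$. Assume that the local monodromy is unipotent and that the Zariski closure of the monodromy group is connected. Let $E$ be a component of $D$. Let $v$ be a non-zero flat section of $\V$ near $E$ whose monodromy translates span $\V_\Q$. Given a morphism $f\colon T\to Y$ from a smooth projective variety with $f(T)\not\subset D$, and a sub-local system $M\subset f^*\V$, write $E_M$ for the part of the divisor $f^*E$ formed by the components near which $v$ is a section of $M$.

\begin{introtheorem}\label{ThmB}
Let $A$ be a big $\Q$-divisor on $Y$ and let $\eps>0$ be rational. There exist a proper closed subset $Z\subset Y$ containing $D$ and an integer $b\geq1$ such that, for all $f$ and $M$ as above with $f(T)\not\subset Z$, either $M\supset b\,f^*\V$ or $\eps f^*A-E_M$ is pseudo-effective.
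\end{introtheorem}

This is a relative of Nori's weak Lefschetz theorem \cite{Nor83}. The idea of proving such theorems by constructing $L^2$ sections on an infinite cover is due to Napier and Ramachandran \cite{NR}. We work on the cover which parametrises rational subspaces of $\V_\Q$. A line bundle which is positive outside a compact subset of this cover turns out to have compact base locus, and this makes possible an induction on the dimension of the subspaces. The passage from pseudo-effectivity to hyperbolicity follows Nadel's method.

Section~\ref{sec:ls} contains the proof of Theorem~\ref{ThmB}. Section~\ref{sec:sv} collects what we need about Shimura varieties. In Section~\ref{sec:main} we prove Theorem~\ref{ThmA} and its corollaries. All varieties are complex and irreducible, and $dd^c$ is normalised so that $dd^c\log|z|^2$ is the Dirac mass at $0$.

\section{Finiteness theorem for local systems}\label{sec:ls}

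In this section we prove Theorem~\ref{ThmB}. We keep its notation and put $U=Y\setminus D$ and $n=\dim Y$. If $\rk\V=1$, then $E_M\neq0$ already implies that $M$ contains a fixed multiple of $f^*\V$. So we assume that $\rk\V\geq2$.

A \textbf{model} is a smooth projective variety $Y'$ with a birational morphism to $Y$, together with a simple normal crossings divisor $D'$ containing the exceptional locus and the preimage of $D$. The assumptions on the monodromy hold on every model. The constructions below apply to any model in place of $Y$.

\subsection{The space of subspaces}

Let $\cY$ be the set of pairs $(y,H)$, where $y\in Y$ and $H$ is the germ at $y$ of a proper sub-local system of $\V_\Q$ which contains a translate of $v$. Thus $H$ is a subspace of a nearby fibre which is stable under the local monodromy at $y$. With the topology of an \'etal\'e space, $\cY$ is a complex manifold. The projection $\pi\colon\cY\to Y$ is a local isomorphism, and a covering over $U$. Let $\cY_r$ be the part of $\cY$ where $\dim H=r$. We omit $\pi^*$ when we pull back forms.

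No connected component of $\cY$ is compact. Indeed, a subspace with finite monodromy orbit is invariant, because the Zariski closure of the monodromy group is connected. An invariant subspace containing a translate of $v$ is the whole fibre.

If $Y'$ is a model with associated space $\cY'$, then $\cY\times_YY'$ is open in $\cY'$ and proper over $\cY$. Hence compactly supported functions, forms and divisors pull back from $\cY$ to $\cY'$.

A \textbf{chart} is a polydisc $P=\{|q_i|<1\}$ in $Y$ whose coordinates extend to $2P$, with $D\cap 2P$ a union of coordinate hyperplanes. A component of $\pi^{-1}(P)$ is \textbf{full} if it maps isomorphically onto $P$. For a compact set $K\subset\cY$, every $y\in Y$ is the centre of a chart $P$ such that
\begin{equation}\label{full}
\text{only finitely many components of $\pi^{-1}(2P)$ meet $K$, and these are full.}
\end{equation}
To see this, remove from $K$ small neighbourhoods of its finitely many points over $y$. What remains is compact and its image avoids $y$.

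The monodromies $\gamma_1,\dots,\gamma_n$ around the coordinate hyperplanes of a chart give an action $a\mapsto\gamma^a$ of $\Z^n$. Let $\Omega$ be a component of $\pi^{-1}(P)$ and let $\Lambda\subset\Z^n$ be the stabiliser of a subspace $H$ belonging to $\Omega$. The element $\gamma^a$ preserves $H$ if and only if $\sum a_i\log\gamma_i$ does, so $\Z^n/\Lambda$ is torsion-free. Choose a basis $\lambda_1,\dots,\lambda_k$ of the annihilator of $\Lambda$ in $\Z^n$. We call the index $i$ \textbf{ramified} on $\Omega$ if $\gamma_iH\neq H$.

\begin{lemma}\label{local}
Let $Y'$ be a model and let $P'$ be the preimage of $P$. The part $\Omega'$ of $\cY'$ over $P'$ which corresponds to $\Omega$ is
\[
\{(y,w)\in P'\times\C^k:\ \text{each monomial $q^{\lambda_j}$ is holomorphic at $y$ with value $e^{w_j}$}\}.
\]
In particular, $\Omega$ is a covering of the complement in $P$ of the ramified hyperplanes, so it is Stein.
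\end{lemma}

\begin{proof}
Outside the boundary, $\Omega'$ is the covering with group $\Z^n/\Lambda$, which is obtained by adjoining logarithms of the $q^{\lambda_j}$. The monodromy around a component $F$ of $D'$ is $\gamma^a$, where $a_i$ is the order of $q_i$ along $F$. So $H$ is stable under the local monodromy at $y$ if and only if every $q^{\lambda_j}$ is a unit at $y$.
\end{proof}

We need a function which detects the ramified part of the boundary. For each component $D_i$ of $D$, let $\sigma_i$ be the canonical section of $\mathcal O(D_i)$, with a smooth metric such that $|\sigma_i|<1$. The monodromy $\gamma_i$ around $D_i$ commutes with the local monodromy at every point of $D_i$, so it is a flat endomorphism of $\V$ on a neighbourhood of $D_i$. Choose a cut-off function $\beta_i$ supported in this neighbourhood and equal to $1$ near $D_i$. Put
\[
\psi(y,H)=\sum_{i:\ \gamma_iH\neq H}\beta_i(y)\log|\sigma_i(y)|^2 .
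\]
Then $\psi\leq0$ is smooth on $\cY$, and $\pm dd^c\psi$ is bounded by a K\"ahler form on $Y$. Uniformly on all components $\Omega$ over a given chart, we have
\begin{equation}\label{psi}
\psi=\sum_{i\ \mathrm{ramified}}\log|q_i|^2+O(1).
\end{equation}

\subsection{Green functions}

A \textbf{Green function} is a compactly supported function $u$ on $\cY$ which is locally the sum of a smooth function and $a\log|g|^2$, with $a\in\Q_{>0}$ and $g\not\equiv0$ holomorphic. Thus $dd^cu=[\cD]-\theta$, where $\cD$ is an effective $\Q$-divisor and $\theta$ is a smooth form, both with compact support. Define
\[
\hat u(y,H)=\sum_{(y,H')\in\cY,\ H'\subset H}u(y,H'),
\]
and define $\hat\cD$ and $\hat\theta$ in the same way.

Suppose that $P$ satisfies \eqref{full} for $\supp u$. The subspaces $H'$ which contribute over $P$ are stable under $\Z^n$, so the condition $H'\subset H$ is constant on each component $\Omega$. Therefore
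\begin{equation}\label{pulled}
\text{$\hat u|_\Omega$ is the pull-back of one of finitely many functions on $2P$.}
\end{equation}

The following proposition is the main step of the proof.

\begin{proposition}\label{key}
Let $\omega$ be a K\"ahler form on $Y$ with rational class, such that $\eps A-2[\omega]$ is big. Let $u$ be a Green function. Suppose that $\omega-\hat\theta\geq c\,\omega$ on $\cY_r$ outside a compact set $K$, for some $c>0$. Then there exist a model $Y'$, a K\"ahler form $\omega'$ on $Y'$ with rational class, a Green function $u'$ supported in $\cY'_r$ and $c'>0$ such that $\eps A-2[\omega']$ is big and
\[
\omega'-\omega\geq c'\omega'\ \text{ on }Y',\qquad
\omega'-\hat\theta-\theta'\geq c'\omega'\ \text{ on }\cY'_r .
\]
\end{proposition}

We first explain how it implies the theorem.

\begin{proof}[Proof of Theorem~\ref{ThmB}]
The pairs $(y,\Q v)$ with $y\in E$ form a compact divisor $\mathcal E\subset\cY_1$. Start with a Green function $u$ supported in $\cY_1$ with divisor $\mathcal E$, and with a K\"ahler form $\omega$ of small rational class. For $r=1,\dots,\rk\V-1$ in turn, we modify the model, $\omega$ and $u$ so that
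\begin{equation}\label{positive}
\omega-\hat\theta\geq c\,\omega\quad\text{on }\cY_1\cup\dots\cup\cY_r
\end{equation}
for some $c\in(0,1]$, keeping $\eps A-2[\omega]$ big and $\cD\geq\mathcal E$.

Suppose that this has been done for $r-1$. For $(y,H)\in\cY_r$, let $H^\circ$ be the sum of the subspaces $H'\subset H$ with $(y,H')\in\supp u$. If $H^\circ=0$, then $\hat\theta(y,H)=0$. Otherwise $\hat\theta(y,H)=\hat\theta(y,H^\circ)$ as forms at $y$. Hence $\omega-\hat\theta\geq c\,\omega$ at $(y,H)$ unless $H^\circ=H$. The points with $H^\circ=H$ form a compact set by \eqref{full}. Apply Proposition~\ref{key} and replace $(\omega,u)$ by $(\omega',u+u')$. This does not change $\hat\theta$ on subspaces of dimension less than $r$, so \eqref{positive} holds for $r$.

At the end we have a model, still denoted by $Y$, such that $\hat\theta\leq\omega$ on all of $\cY$. Let $Z$ be the image in the original variety of the boundary and of an effective $\Q$-divisor of class $\eps A-2[\omega]$. Pseudo-effectivity is preserved by birational push-forward, so we may assume that $T$ maps to the final model.

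Write $H_\Z=H\cap\V$. By \eqref{full} there is an integer $e\geq1$ with the following property. If $H_1,\dots,H_j$ are points of $\supp u$ over the same point of $Y$, and $H'\subset\sum H_i$ is either another such point or the whole fibre, then $eH'_\Z\subset\sum H_{i,\Z}$. Let $N$ bound the number of points of $\supp u$ in a fibre. Choose $C\geq1$ such that the sum of $\theta$ over any subset of a fibre is at most $C\omega$. Let $J\geq NC$ be an integer. Suppose that $v$ is $a$ times a primitive vector, with $a\geq1$, and put $b=ae^J$.

Assume that $M\not\supset b\,f^*\V$. For $t\geq0$ let $\cT_t$ be the union of the components of $T\times_Y\cY$ on which $ae^tH_\Z\subset M$. These sets increase with $t$. Summing $u$ over the fibres of $\cT_t\to T$ gives a function $u_t$ on $T$ with
\[
dd^cu_t=[\cD_t]-\theta_t,
\]
where $\theta_t$ is smooth and $\cD_t\geq E_M$.

Fix $x\in T$ lying over the complement of the boundary. For all but at most $N$ values of $t$, the sets $\cT_t$ and $\cT_{t+1}$ contain the same points of $\supp u$ over $x$. Take such a value $t<J$, and let $H$ be the sum of the corresponding subspaces. Then $H$ is a proper subspace, since otherwise $M\supset ae^{t+1}f^*\V$. Every $H'\subset H$ in $\supp u$ belongs to $\cT_{t+1}$, hence to $\cT_t$. So at $x$ the form $\theta_t$ is zero or equals $f^*\hat\theta(\,\cdot\,,H)$, and in both cases $\theta_t\leq f^*\omega$. Averaging gives
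\[
\frac1J\sum_{t<J}\theta_t\leq\Bigl(1+\frac{NC}J\Bigr)f^*\omega\leq2f^*\omega .
\]
Thus $2f^*[\omega]-J^{-1}\sum_{t<J}\cD_t$ is nef, and so $\eps f^*A-E_M$ is pseudo-effective.
\end{proof}

\subsection{Proof of Proposition~\ref{key}}

Put $\Theta=\omega-\hat\theta$. Choose finitely many charts $P_\alpha$ which satisfy \eqref{full} for $K\cup\supp u$ and such that the $\frac12P_\alpha$ cover $Y$. A component of the part of $\cY_r$ over $P_\alpha$ is \textbf{near} if it meets $K$, and \textbf{far} otherwise. Choose cut-off functions $\chi_\alpha$ with compact support in $P_\alpha$ which are equal to $1$ on $\frac34P_\alpha$.

For a sufficiently divisible integer $m$, the class $m[\omega]$ and the function $m\hat u$ define a Hermitian line bundle $\cL$ on $\cY_r$ with curvature $m\Theta$. For $0<\delta<1$ we give $\cL$-valued forms the norm
\[
\|s\|^2=\int|s|^2e^{-(1-\delta)\psi}\,\omega^n .
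\]
Let $\cH_\delta$ be the space of holomorphic $\cL$-valued $n$-forms of finite norm on $\cY_r$. It shrinks as $\delta$ decreases. Let $\cF_\alpha$ be the analogous space on the union of the far components over $P_\alpha$.

We will show that for small $\delta$ the base locus of $\cH_\delta$ is compact on a suitable model. The model has to be chosen before $\delta$, so the first estimates must be uniform in $\delta$.

For large $m$ the weighted metric has curvature at least $mc\,\omega/2$ on the far components, which are Stein. By H\"ormander's theorem \cite[Chapter~VIII, Theorem~6.1]{Dem}, every $\db$-closed $(n,1)$-form $\xi$ of finite norm on a far component is $\db g$, where the solution of minimal norm satisfies
\begin{equation}\label{horm}
\|g\|\leq C_1m^{-1/2}\|\xi\| .
\end{equation}
The constants $C_1,C_2,\dots$ do not depend on $m$, $\delta$ or the component. We take $m$ large in terms of them.

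\begin{claim}\label{c1}
There is an integer $d$, independent of $\delta$, with the following property. Let $\mathcal N\subset\cF_\alpha$ be a linear subspace orthogonal to the restrictions of all elements of $\cH_\delta$. If $\|(1-\chi_\alpha)h\|\leq\|h\|/4$ for all $h\in\mathcal N$, then $\dim\mathcal N\leq d$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{c1}]
Let $\cC$ be the Hilbert space of $\db$-closed $(n,1)$-forms of finite norm on $\cY_r$. For $\xi\in\cC$ let $S_\alpha\xi$ be the minimal solution of $\db g=\xi$ over $P_\alpha$. Take a partition of unity $(\phi_\alpha)$ subordinate to $(P_\alpha)$ and put
\[
Q=\sum\phi_\alpha S_\alpha,\qquad R=\sum\db\phi_\alpha\wedge S_\alpha,\qquad\text{so that}\quad\db Q=1+R .
\]
By \eqref{horm}, the far components contribute operators of norm at most $C_2m^{-1/2}$ to $Q$ and $R$. The near components are finitely many polydiscs on which $\psi$ is bounded. On these $S_\alpha$ is bounded uniformly in $\delta$. By interior elliptic estimates and Rellich's lemma, their contributions map the unit ball of $\cC$ into a compact set of forms which does not depend on $\delta$. Hence
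\[
Q=Q'+F_1,\qquad R=R'+F_2,
\]
where $Q'$ and $R'$ have norm at most $2C_2m^{-1/2}\leq1/2$, and $\rk F_1+\rk F_2\leq d$ for some $d$ independent of $\delta$.

Let $p$ be the orthogonal projection onto $\cC$. Then $1+pR'$ is an automorphism of $\cC$ whose inverse has norm at most $2$, and it agrees with $\db Q$ on $\ker F_1\cap\ker F_2$. The image $\cC_0$ of this subspace has codimension at most $d$ in $\cC$. Every $\xi\in\cC_0$ is $\db g$ with $\|g\|\leq4C_2m^{-1/2}\|\xi\|$.

If $\dim\mathcal N>d$, there is a non-zero $h\in\mathcal N$ with $\db(\chi_\alpha h)\in\cC_0$. As $m$ is large, $\db(\chi_\alpha h)=\db g$ with $\|g\|\leq\|h\|/4$. Then $s=\chi_\alpha h-g$ belongs to $\cH_\delta$, and its restriction is within $\|h\|/2$ of $h$. So it is not orthogonal to $h$, a contradiction.
\end{proof}

For a model $Y'$, let $\mu=\mu(Y')$ be the largest multiplicity in the pull-back of $D$. The pull-backs of $\omega$ and $u$ define $\cL$ on $\cY'_r$. We regard our $n$-forms as sections of $K_Y\otimes\cL$ on a dense open subset of $\cY'_r$.

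\begin{claim}\label{c2}
Let $Y'$ be a model and suppose that $\delta\mu<1$. Then the elements of $\cH_\delta$ extend holomorphically to $\cY'_r$. Let $\Omega$ be a far component over $P_\alpha$ and let $x\in\Omega'$ lie over $\frac12P_\alpha$. Evaluation at $x$ is a non-zero bounded functional on $\cF_\alpha$. A unit vector $h_x$ orthogonal to its kernel has the following properties:
\begin{enumerate}[\rm (a)]
\item $h_x$ is supported on $\Omega$, and $\|(1-\chi_\alpha)h_x\|\leq1/8$;
\item $h_x$ tends weakly to zero as $|w(x)|\to\infty$, where $w$ is as in Lemma~\ref{local}.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of Claim~\ref{c2}]
Let $h$ be a holomorphic form of finite norm on any component over $P_\alpha$. Apply the mean value inequality on polydiscs of radius $|q_i|/8$ in the ramified coordinates and $1/8$ in the others. By \eqref{psi} and \eqref{pulled},
\begin{equation}\label{growth}
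|h|^2\leq C(m)\,e^{-\delta\psi}\|h\|^2\quad\text{over }\tfrac34P_\alpha .
\end{equation}
Along a boundary divisor $\{t=0\}$ of $Y'$, this bounds $|h|$ by a multiple of $|t|^{-\delta\mu}$. Since $\delta\mu<1$, the singularity is removable. Cauchy's formula shows that evaluation at $x$ is bounded.

After trivialising the bundles, the norm on holomorphic functions $F$ on $\Omega$ is equivalent to the one given by
\[
\int_\Omega|F|^2\prod_i|q_i|^{2a_i-2}\,|dq_i|^2,
\]
where $a_i=\delta$ for ramified $i$ and $a_i=1$ otherwise. The coordinates $z_i=\log q_i$ identify the complement of the coordinate hyperplanes in $\Omega$ with $\{\operatorname{Re}z_i<0\}/2\pi\sqrt{-1}\,\Lambda$, and $w_j=\lambda_j\cdot z$. Let
\[
\Xi=\{\rho\in\R^n:\ \rho\cdot\Lambda\subset\Z,\ \rho_i>-a_i\text{ for all }i\}.
\]
This is a disjoint union of open subsets of translates of $\sum\R\lambda_j$. By Plancherel's theorem in the variables $\operatorname{Im}z$, the map
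\[
\varphi\longmapsto F=\int_\Xi\varphi(\rho)e^{\rho\cdot z}\,d\rho
\]
is an isomorphism from $L^2\bigl(\Xi,\prod(\rho_i+a_i)^{-1}d\rho\bigr)$ onto our space of functions. If $\varphi$ is supported near $0\in\Xi$, then $F$ is an entire function of $w$, which can be chosen non-zero at $w(x)$. So evaluation at $x$ is non-zero.

If $\varphi$ is smooth with compact support, then each $w_jF$ has finite norm, by integration by parts. Such $F$ are dense, and they satisfy
\[
|w_j(x)|\,|\langle F,h_x\rangle|=|\langle w_jF,h_x\rangle|\leq\|w_jF\| .
\]
This proves (b).

The form $h_x$ is supported on $\Omega$ because evaluation at $x$ factors through restriction to $\Omega$. It is orthogonal to all holomorphic multiples of $q_i-q_i(x)$. So $\overline{(q_i-q_i(x))}\,h_x$ is orthogonal to all holomorphic forms, and is therefore the minimal solution of $\db g=d\bar q_i\wedge h_x$. By \eqref{horm} its norm is at most $C_3m^{-1/2}$. At each point of the support of $1-\chi_\alpha$ we have $|q_i-q_i(x)|\geq1/4$ for some $i$. This proves (a) for large $m$.
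\end{proof}

We now fix $m$. In addition to the conditions above, we require that $\eps A-2(1+C_4/m)[\omega]$ is big, where $C_4$ is a positive integer such that $C_4\,\omega$ bounds the curvature of $K_Y$.

\begin{claim}\label{c3}
There is a model $Y'$ such that, whenever $\delta\mu(Y')<1$, the set $B\subset\cY'_r$ of common zeros of $\cH_\delta$ is compact.
\end{claim}

\begin{proof}[Proof of Claim~\ref{c3}]
Call a far component $\Omega$ over $P_\alpha$ \textbf{obstructed} if, for some model $Y'$ and some $\delta<1/\mu(Y')$, the space $\cH_\delta$ has a common zero $x\in\Omega'$ over $\frac12P_\alpha$. Then $x$ remains a common zero for all smaller $\delta$, and $h_x$ is orthogonal to $\cH_\delta$.

There are at most $d$ obstructed components over each chart. Otherwise we could choose one small $\delta$ for $d+1$ of them. The resulting forms $h_x$ would have disjoint supports, and by Claim~\ref{c2}(a) their span would contradict Claim~\ref{c1}.

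For each obstructed component, each $q^{\lambda_j}$ is up to a unit a quotient of two monomials in the $\sigma_i$. Choose a model $Y'$ on which the ideals generated by these finitely many pairs of monomials become invertible. The $q^{\lambda_j}$ then define holomorphic maps to $\mathbb P^1$. By Lemma~\ref{local}, the map $w$ is proper on the part of an obstructed $\Omega'$ over the closure of $\frac12P_\alpha$.

Suppose that $B$ contains a sequence $x_\nu$ which leaves every compact set. The near components are full and finite in number. So we may assume that all $x_\nu$ lie in one obstructed $\Omega'$, over $\frac12P_\alpha$, and then $|w(x_\nu)|\to\infty$. By Claim~\ref{c2}(b), both $h_{x_\nu}$ and $(1-\chi_\alpha)h_{x_\nu}$ tend weakly to zero. We can thus choose $d+1$ indices for which the pairwise inner products in both sequences are arbitrarily small. The span of the corresponding $h_{x_\nu}$ contradicts Claim~\ref{c1}.
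\end{proof}

Fix this model, and let $\psi'$ be the analogue of $\psi$ on $\cY'$.

\begin{claim}\label{c4}
If $\delta\mu<1$ and $s\in\cH_\delta$, then $|s|^2e^{2\delta\mu\psi'}$ tends to zero at infinity on $\cY'_r$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{c4}]
Over a small chart of $Y'$ with boundary coordinates $t_i$, the estimate \eqref{growth} gives $|s|^2\leq C\prod|t_i|^{-2\delta\mu}$ on all components. On each component the maximum principle removes the unramified factors. Thus $|s|^2\leq C'e^{-\delta\mu\psi'}$.

It remains to consider a sequence $x_\nu\to\infty$ on which $\psi'$ is bounded. We may assume that its image converges to the centre of a chart. By \eqref{psi}, a subsequence lies in pairwise distinct full components over this chart. The norm of $s$ on these components tends to zero, so $|s(x_\nu)|\to0$ by Cauchy's formula.
\end{proof}

We can now construct $u'$. Choose a K\"ahler form $\omega_1$ on $Y'$ with rational class such that $2\mu\,dd^c\psi'\geq-\omega_1$. Choose a rational $\delta<1/\mu$ so small that the form
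\[
\omega_2=(1+C_4/m)\,\omega+\delta\omega_1
\]
still has $\eps A-2[\omega_2]$ big. Let $O\subset\cY'_r$ be a relatively compact open set containing $B$ and the preimage of $K$. Choose $s_1,\dots,s_l\in\cH_\delta$ with no common zero on $\partial O$, and put
\[
\tau=\frac1m\Bigl(\log\sum|s_i|^2+2\delta\mu\psi'\Bigr)+\tau_0,
\]
where the constant $\tau_0$ is such that $\tau>1$ on $\partial O$. Then $dd^c\tau\geq\hat\theta-\omega_2$. Outside $O$ the zero function satisfies the same inequality, because $\Theta\geq0$ there.

Let $u'=\tau$ on $O$. Outside $O$, let $u'$ be a regularised maximum of $\tau$ and $0$ which equals $\tau$ where $\tau\geq1$ and vanishes where $\tau\leq-1$. Then $dd^cu'\geq\hat\theta-\omega_2$ everywhere, and $u'$ has compact support by Claim~\ref{c4}.

The singularities of $u'$ are given by the ideal $(s_1,\dots,s_l)$ on $O$. Its zero set is compact. It is also nowhere dense, because every component of $\cY'_r$ which meets $O$ meets $\partial O$. By \eqref{full}, the product of this ideal over the sheets of $\cY'_r$ is a non-zero coherent ideal on $Y'$. Pass to a model on which this product is invertible. Each factor is then invertible, so $u'$ becomes a Green function with $\theta'\leq\omega_2-\hat\theta$. Finally, let $\omega'$ be the sum of $\omega_2$ and a small rational K\"ahler form on this model. This proves Proposition~\ref{key}. \qed

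\section{Shimura varieties}\label{sec:sv}

This section fixes the terminology and recalls two standard tools: the algebraic monodromy group of a subvariety, and a criterion for hyperbolicity.

\subsection{Shimura varieties over a given one}\label{ssec:over}

Let $\gG$ be an adjoint group over $\Q$, let $X$ be a connected component of a Shimura datum for $\gG$, and let $\Gamma\subset\gG(\Q)^+$ be an arithmetic subgroup. Put $S=\Gamma\bs X$. A \textbf{special subdomain} $X'\subset X$ is a connected component of a Shimura subdatum, and a \textbf{special subvariety} is the image of a special subdomain. Components of intersections of special subdomains are special.

Let $X'$ be a special subdomain of positive dimension with generic Mumford--Tate group $\gG'$. Let $\Gamma'\subset\Gamma$ be a subgroup which stabilises $X'$ and contains the image of a congruence subgroup of the simply connected cover of $\gG'^{\mathrm{der}}$. Then $S'=\Gamma'\bs X'$ is a \textbf{Shimura variety over $S$}. The morphism $S'\to S$ is finite, and $\Gamma'\cap\gG'(\Q)$ has finite index in $\Gamma'$.

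Each $\Q$-simple factor $\gH$ of $\gG'^{\mathrm{ad}}$ gives a projection $X'\to X_\gH$. The elements of $\Gamma'$ which descend to $X_\gH$ act on it through a lattice. The \textbf{size} of $S'$ is the least covolume of these lattices, measured in the Bergman metrics.

Zarhin's trick \cite{Zar} makes the moduli space of abelian varieties of dimension $g$ with a polarisation of any type into a Shimura variety over $\cA_{8g}$; see \cite[Section~4.1]{OS}. The same then holds after imposing Hodge classes and level structures. Similarly, by \cite[Section~4.3]{OS}, which builds on \cite{Cha}, the orthogonal Shimura varieties attached to polarised K3 surfaces of all degrees are Shimura varieties over a single one.

\subsection{Monodromy of a subvariety}\label{ssec:mon}

Let $W\subset S$ be a closed subvariety of positive dimension. Choose an irreducible component $\wt W$ of its preimage in $X$, with stabiliser $\Gamma_W\subset\Gamma$. Let $X_W$ be the smallest special subdomain containing $\wt W$. Let $\gM$ be its generic Mumford--Tate group and let $Z_W\subset S$ be its image. Let $\gG_W$ be the identity component of the Zariski closure of $\Gamma_W$. By \cite[Theorem~1]{And} and \cite[Section~3]{Moo}, the group $\gG_W$ is normal in $\gM^{\mathrm{der}}$, and $\wt W$ lies in one orbit of $\gG_W(\R)^+$.

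Let $\Pi$ be the quotient of $\Gamma_W$ by the finite normal subgroup which fixes $\wt W$ pointwise. This subgroup fixes a Hodge generic point of $X_W$, so it centralises $\gM$ and acts trivially on $X_W$. Conversely, an element of $\Gamma_W$ which centralises $\gG_W$ acts trivially on the orbit containing $\wt W$, since each point of this orbit is the only fixed point in it of its stabiliser. Hence $\Pi$ is a subgroup of $\gA(\Q)$, where $\gA=\Aut(\Lie\gG_W)$.

Fix a neat normal subgroup $\Gamma_1\subset\Gamma$ of finite index and let $\Pi_1\subset\Pi$ be the image of $\Gamma_W\cap\Gamma_1$. A neat group has connected Zariski closure, so $\Gamma_W\cap\Gamma_1\subset\gG_W(\Q)$ and $\Pi_1$ is a Zariski dense subgroup of $\gA^\circ=\gG_W^{\mathrm{ad}}$.

We can choose a smooth dense open subset $U\subset W$ with the following properties.
\begin{enumerate}[\rm (U1)]
\item The preimage of $U$ in $X$ is a manifold which covers $U$. Its component $\wt U\subset\wt W$ is then a Galois covering of $U$ with group $\Pi$.
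\item No point of $\wt U$ lies in a $\Gamma$-translate of $X_W$ other than $X_W$.
\end{enumerate}
The second property can be arranged because $X_W$ is minimal. Put $U_1=\Pi_1\bs\wt U$. The local monodromy on a normal crossings compactification of $U_1$ is quasi-unipotent by Borel's theorem, hence unipotent by neatness.

\subsection{A criterion for hyperbolicity}

Let $L$ be the ample $\Q$-line bundle on $S^*$ induced by $K_X$. The Petersson metric on $L$ has at most logarithmic growth at the boundary \cite[Theorem~3.1]{Mum}. Its curvature is a K\"ahler form $\omega_X$ on $X$, with non-positive bisectional curvature and with holomorphic sectional curvature bounded above by a negative constant. By the Gauss equation there is $\kappa>0$ such that on every complex submanifold of $X$, of any dimension $d$,
\begin{equation}\label{ricci}
dd^c\log\omega_X^d\geq\kappa\,\omega_X .
\end{equation}
Here $\log\omega_X^d$ is the logarithm of the density in local coordinates. From now on we fix a rational number $\eps$ with $0<\eps\leq\kappa/(4\dim X)$.

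\begin{lemma}\label{hyp}
Let $T$ be a smooth projective variety of dimension $d\geq1$ and let $f\colon T\to S^*$ be generically finite onto its image. Let $N$ be a simple normal crossings divisor such that $f$ maps $T\setminus N$ to $S$ and lifts locally to $X$ there. If $\eps f^*L-N$ is pseudo-effective, then $T$ is of general type and pseudo-Kobayashi hyperbolic. It has no Zariski dense entire curve, and every Zariski dense holomorphic map from the punctured disc to $T$ extends over the puncture.
\end{lemma}

\begin{proof}
Since $f^*L$ is big, we have $2\eps f^*L\sim_\Q N+R+B$ with $R$ effective and $B$ ample. Let $\omega_B$ be a K\"ahler form of class $B$. Using the Petersson metric we obtain a function $\varphi$ such that
\[
dd^c\varphi=\omega_B-2\eps f^*\omega_X\quad\text{outside }N\cup R,
\]
and $e^\varphi$ is bounded by $|\sigma_N|^2|\sigma_R|^2$ times a power of $-\log|\sigma_N|$, up to a constant. By the Schwarz lemma $f^*\omega_X$ has at most Poincar\'e growth along $N$. Hence $\eta=e^{2\varphi}f^*\omega_X$ extends by zero to a continuous semi-positive form on $T$. It is positive on a dense Zariski open subset, and $\eta\leq C\omega_B$.

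By \eqref{ricci} and the choice of $\eps$, we have $dd^c\log\eta^d\geq2\omega_B$ where $\eta>0$. As $\log\eta^d$ is locally bounded above, this inequality holds on $T$ in the sense of currents. So $K_T$ is big.

In the same way, a holomorphic map $\phi$ from a domain in $\C$ to $T$ satisfies
\[
dd^c\log\phi^*\eta\geq2\phi^*\omega_B\geq2C^{-1}\phi^*\eta
\]
wherever $\phi^*\eta\neq0$. By the Ahlfors--Schwarz lemma, $\phi^*\eta$ is bounded by a fixed multiple of the Poincar\'e metric on a disc or a punctured disc, and vanishes if the domain is $\C$. This gives the statements on the Kobayashi pseudodistance and on entire curves.

For a Zariski dense punctured disc, write $\phi^*\eta=\lambda\,|dz|^2$. The function $\log(|z|^2\lambda)$ is subharmonic, bounded above near $0$ and not identically $-\infty$. So its Laplacian has finite mass near $0$. Therefore $\phi$ has finite $\omega_B$-area near $0$, and it extends holomorphically.
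\end{proof}

\section{Finiteness theorem for exceptional loci}\label{sec:main}

In this section we prove Theorem~\ref{ThmA} in the following form. Call a closed subvariety $V$ of a Shimura variety $S'$ over $S$ \textbf{good} if its closure in $S'^*$ has a resolution $T$ which satisfies the hypotheses of Lemma~\ref{hyp} for some $N$.

\begin{theorem}\label{main}
There exist a finite set $\cZ$ of special subvarieties of $S$ and a constant $v_0$ with the following property. Let $S'$ be a Shimura variety over $S$ of size greater than $v_0$, and let $V\subset S'$ be a closed subvariety of positive dimension which is not good. Then some member of $\cZ$ contains the image of $V$ but not the image of $S'$.
\end{theorem}

The proof is by Noetherian induction on a subvariety $W\subset S$ which contains the image of $V$. If $V$ is not good and is sufficiently general in $W$, then Theorem~\ref{ThmB} shows that its monodromy spans a ring of bounded index on some simple factor. We first show that this forces the monodromy group itself to be adelically large.

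\subsection{From rings to groups}

Let $\gH$ be an adjoint $\Q$-simple group with Lie algebra $\mathfrak h$ and simply connected cover $\wt\gH$. By Jordan's theorem there is a constant $J$ such that every finite linear group of degree $\dim\mathfrak h$, of order invertible in the ground field, has an abelian normal subgroup of index at most $J$. The absolutely irreducible representations of such a group have dimension at most $J$.

Fix a $\Q$-representation $R_\gH$ of $\gH$ which contains $\mathfrak h$ and which contains over $\overline\Q$, for each simple factor of $\gH_{\overline\Q}$, an irreducible representation of that factor of dimension greater than $J$. For a group $\Delta$ acting on a representation $R$, we write $\Z[\Delta]$ for its $\Z$-span in $\End(R)$.

\begin{lemma}\label{group}
Let $\Pi_0$ be a Zariski dense subgroup of an arithmetic subgroup of $\gH(\Q)$, and let $b\geq1$. There is a compact open subgroup $K_0\subset\wt\gH(\mathbb A_f)$ with the following property. If $\Delta\subset\Pi_0$ is a subgroup with $\Z[\Delta]\supset b\,\Z[\Pi_0]$ in $\End(R_\gH)$, then the closure of the preimage $\wt\Delta\subset\wt\gH(\Q)$ of $\Delta$ contains $K_0$.
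\end{lemma}

\begin{proof}
Fix integral models. First let $\ell$ be a prime which is large in terms of $\Pi_0$ and $b$. Then $\Delta$, $\Pi_0$ and $\gH$ have the same stable subspaces in the reduction of $R_\gH$ over $\overline\F_\ell$, and the irreducible constituents of $R_\gH$ remain irreducible. By the choice of $R_\gH$, the image of $\Delta$ in each simple factor of $\gH_{\overline\F_\ell}$ has order divisible by $\ell$.

Consider the span of the logarithms of the elements of order $\ell$ in the reduction of $\Delta$. It is $\Delta$-stable, hence an ideal of $\mathfrak h_{\F_\ell}$. It projects non-trivially to each simple factor, so it is all of $\mathfrak h_{\F_\ell}$. The one-parameter subgroups through these elements therefore generate $\gH_{\F_\ell}$. By \cite[Theorem~B]{Nor87}, the reduction of $\Delta$ contains every element of order $\ell$ in $\gH(\F_\ell)$. Commutators of elements of $\Delta$ lift to $\wt\Delta$, and $\wt\gH(\F_\ell)$ is perfect. So $\wt\Delta$ surjects onto $\wt\gH(\F_\ell)$.

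The usual Frattini and Goursat arguments from the proof of strong approximation (see \cite{MVW} and \cite[Section~5]{Nor87}) now show that the closure of $\wt\Delta$ contains $\prod_{\ell\geq\ell_1}\wt\gH(\Z_\ell)$, with $\ell_1$ independent of $\Delta$.

Next fix $\ell<\ell_1$. We claim that the $\ell$-adic closures of all the groups $\Delta$ contain a common open subgroup of $\gH(\Q_\ell)$. By compactness of the space of closed subgroups of the closure of $\Pi_0$, it is enough to treat a sequence of such closures converging to a group $\Delta_\infty$. The $\Z_\ell$-span of $\Delta_\infty$ contains $b\,\Z_\ell[\Pi_0]$, so the Lie algebra of $\Delta_\infty$ is an ideal. By the choice of $R_\gH$, the image of $\Delta_\infty$ in each simple factor is infinite. Hence $\Delta_\infty$ is open, and the same argument applies to each term of the sequence. An open pro-$\ell$ subgroup of $\Delta_\infty$ has open Frattini subgroup, so it lies in all but finitely many terms. This proves the claim.

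Lifting commutators gives a common open subgroup of $\wt\gH(\Q_\ell)$ for each $\ell<\ell_1$. A closed subgroup of a product of pro-$\ell$ groups for distinct primes is the product of its projections. Intersecting with a fixed product of open pro-$\ell$ subgroups therefore gives $K_0$.
\end{proof}

\subsection{Subvarieties with a fixed ambient variety}

\begin{proposition}\label{step}
Let $W\subset S$ be a closed subvariety of positive dimension. There exist a proper closed subset $W'\subset W$ and a constant $v_W$ with the following property. Let $S'$ be a Shimura variety over $S$ of size greater than $v_W$ whose image lies in $Z_W$. Then every closed subvariety $V\subset S'$ of positive dimension whose image lies in $W$ but not in $W'$ is good.
\end{proposition}

\begin{proof}
We use the notation of Section~\ref{ssec:mon}. Choose a representation $R_0$ of $\gA$ whose restriction to $\gA^\circ$ contains $R_\gH$ for every $\Q$-simple factor $\gH$. Let $R=R_0\otimes\Q[\Pi/\Pi_1]$, and let $R_\Z$ be a $\Pi$-stable lattice. Conjugation makes $\End(R_\Z)$ a local system on $U$.

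Let $Y$ be a smooth projective compactification of $U$ which maps to $S^*$ and has simple normal crossings boundary $D=\sum D_i$. Since $L$ is big on $Y$, there is an integer $b_0$ such that
\begin{equation}\label{b0}
\tfrac\eps2L-\tfrac1{b_0}D\ \text{ is $\Q$-linearly equivalent to an effective divisor.}
\end{equation}

A \textbf{type} is a pair $(a,B)$, where $a=(a_i)$ is a non-zero vector of non-negative integers with $\sum a_i\leq b_0$, and $B$ is a connected component of $\bigcap_{a_i>0}D_i$ near which the local monodromy $\gamma^a=\prod\gamma_i^{a_i}$ is non-trivial in $\Pi$. There are finitely many types. Choose a smooth projective compactification $Y_1\to Y$ of $U_1$, with simple normal crossings boundary, on which the ideal of each $B$ defines a divisor $\sum m_EE$.

For each type and each of these components $E$, the element $\gamma^a$ gives a flat section $v$ of $\End(R_\Z)$ near $E$. Let $\V$ be the saturated sub-local system on $U_1$ spanned by its translates. Apply Theorem~\ref{ThmB} to these data, with $A=L$ and with a rational $\eps_1>0$ in place of $\eps$. We choose $\eps_1$ so that $\eps_1\sum m_E\leq\eps/2$, where the sum is over all types and all $E$. Let $W'$ be a proper closed subset of $W$ which contains $W\setminus U$, the image of the divisor in \eqref{b0} and the images of the finitely many closed sets given by Theorem~\ref{ThmB}.

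Now let $S'$ have image in $Z_W$, and let $V\subset S'$ have image in $W$ but not in $W'$. Suppose that $V$ is not good. We have to bound the size of $S'$ in terms of $W$.

Choose a resolution $T$ of the closure of $V$ with a morphism $f\colon T\to Y$, such that the complement of $T^\circ=f^{-1}(U)$ has simple normal crossings. Lift a small open subset of $T^\circ$ to $X'$. After conjugating $(X',\Gamma')$ by an element of $\Gamma$, we may assume that this lift has its image in $\wt U$. Let $\Delta\subset\Pi$ be the resulting monodromy group of $T^\circ$, and put $\Delta_1=\Delta\cap\Pi_1$.

\smallskip
\emph{Step 1. For some $\Q$-simple factor $\gH$ of $\gA^\circ$ we have $\Z[\Delta_1]\supset b\,\Z[\Pi_1]$ in $\End(R_\gH)$, with $b$ depending only on $W$.}

Let $N$ be the sum of the components of $T\setminus T^\circ$ with non-trivial local monodromy in $\Pi$. Near a point outside $N$, the lift of $f$ to the bounded convex domain $X$ is single-valued, so it extends. As $V$ is not good, $\eps f^*L-N$ is not pseudo-effective.

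Let $F$ be a component of $N$ and let $a_i$ be its multiplicity in $f^*D_i$. Its local monodromy is $\gamma^a$. The sum of the components with $\sum a_i>b_0$ is at most $f^*D/b_0$. Every other component has a type $(a,B)$, with $f(F)\subset B$. Let $N_{a,B}$ be the sum of the components of this type.

Let $T_1$ be a smooth compactification of the cover of $T^\circ$ defined by $\Delta_1$, with morphisms to $T$ and $Y_1$. The ring $\Z[\Delta]\subset\End(R_\Z)$ defines a local system on $T^\circ$. For each $\V$ as above, put $M=\Z[\Delta]\cap\V$ on $T_1$. Near $N_{a,B}$ the section $\gamma^a$ is an element of the monodromy group, so it lies in $\Z[\Delta]$. Also, the ideal of $B$ vanishes along $N_{a,B}$. Hence the pull-back of $N_{a,B}$ to $T_1$ is at most $\sum m_EE_M$.

If all the classes $\eps_1L-E_M$ were pseudo-effective on $T_1$, then by \eqref{b0} the class $\eps f^*L-N$ would be pseudo-effective on $T_1$, and hence on $T$. So by Theorem~\ref{ThmB}, one of the lattices $M$ contains a fixed multiple of its $\V$. This means that $\Z[\Delta]$ contains a fixed multiple of every $\Pi_1$-conjugate of an element $\gamma\neq1$ taken from a fixed finite subset of $\Pi$.

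Let $\Pi_\gamma$ be the group generated by these conjugates. The ring $\Z[\Pi_\gamma]$ is spanned by products of a bounded number of them, so $\Z[\Delta]\supset b_1\Z[\Pi_\gamma]$ with $b_1$ depending only on $W$. Because of the factor $\Q[\Pi/\Pi_1]$ in $R$, the spans of the cosets of $\Pi_1$ are linearly independent. Therefore
\[
\Z[\Delta_1]\supset b_1\Z[\Pi_\gamma\cap\Pi_1].
\]
The group $\Pi_\gamma\cap\Pi_1$ is normal in $\Pi_1$ and contains the commutators of $\gamma$ with elements of $\Pi_1$. These are not all trivial, because $\gA^\circ$ has trivial centraliser in $\gA$. So the Zariski closure of $\Pi_\gamma\cap\Pi_1$ contains a $\Q$-simple factor $\gH$ of $\gA^\circ$. In $\End(R_\gH)$ the ring $\Z[\Pi_\gamma\cap\Pi_1]$ then has finite index in $\Z[\Pi_1]$. This completes Step~1.

\smallskip
\emph{Step 2. The size of $S'$ is bounded.}

The domain $X'$ lies in a $\Gamma$-translate of $X_W$ and meets $\wt U$. By (U2) we have $X'\subset X_W$, so $\gG'\subset\gM$.

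Continue our lift along a loop in $T^\circ$. The result is again a lift to $X'$ of the map to $S'$, so it is the translate of the original lift by some $\gamma'\in\Gamma'$. It also has its image in $\wt U$. By (U1), the element $\gamma'$ lies in $\Gamma_W$ and represents the monodromy of the loop. Thus $\Delta$ is contained in the image of $\Gamma'\cap\Gamma_W$.

The group $\gH$ is a factor of $\gM^{\mathrm{ad}}$, so there is a projection $X_W\to X_\gH$. An element of $\Gamma_W$ with image in $\Pi_1$ descends to $X_\gH$, where it acts through the projection $\Pi_1\to\gH(\Q)$. Let $\Delta_\gH$ be the image of $\Delta_1$ under this projection. By Step~1 and Lemma~\ref{group}, the closure of the preimage of $\Delta_\gH$ in $\wt\gH(\mathbb A_f)$ contains a compact open subgroup $K_0$ which depends only on $W$ and $\gH$.

In particular $\Delta_\gH$ is Zariski dense. As $\Gamma'\cap\gG'(\Q)$ has finite index in $\Gamma'$, the homomorphism $\gG'\to\gH$ is surjective. So $\gH$ is a factor of $\gG'^{\mathrm{ad}}$, and $X'\to X_\gH$ is the corresponding projection.

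The lattice induced by $\Gamma'$ on $X_\gH$ contains $\Delta_\gH$ and the image of a congruence subgroup of $\wt\gH(\Q)$. Its preimage in $\wt\gH(\Q)$ is open, hence closed, in the congruence topology. It therefore contains $K_0\cap\wt\gH(\Q)$. So the size of $S'$ is at most the covolume of this fixed lattice. We take for $v_W$ the maximum of these covolumes over the factors $\gH$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Apply Proposition~\ref{step} to $W=S$, then to the irreducible components of $W'$ of positive dimension, and so on. The dimension drops at each stage, so this produces a finite set $\mathcal W$ of subvarieties. Let $\cZ=\{Z_W:W\in\mathcal W\}$ and let $v_0$ be the largest of the constants $v_W$.

Let $S'$ and $V$ be as in the theorem. Choose $W\in\mathcal W$ of least dimension containing the image of $V$. This image is not contained in $W'$. As $V$ is not good, Proposition~\ref{step} shows that the image of $S'$ is not contained in $Z_W$. But $Z_W$ contains the image of $V$. \qed

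\medskip

Theorem~\ref{ThmA} follows. Every closed subvariety of positive dimension not contained in $\Sigma$ is good, so Lemma~\ref{hyp} gives (i). For (ii) and (iii), apply the lemma to the Zariski closure of the image of the holomorphic map, after lifting the map to the resolution $T$.

Corollary~\ref{CorA1} is the case $S=\cA_g$ and $X'=X$. Here the size is proportional to the degree of the cover, and $\Sp_{2g}(\Z)$ has finitely many subgroups of each index. Corollary~\ref{CorA2} is the case $S=\cA_{8g}$, by Section~\ref{ssec:over}.

\medskip

\noindent{\bf Remark.} The proof gives no explicit value of $v_0$ and no explicit list $\cZ$, and it says nothing about Shimura varieties of small size. If one grants the Bombieri--Lang conjecture, then part (i) of Theorem~\ref{ThmA} implies that $S'\setminus\Sigma$ has only finitely many points over each number field of definition.

\end{document}
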